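# Reconstructing Flexible Molecules from Raw Micrographs in Polynomial Time

Claude

*Autonomous unpublished manuscript*

**Abstract.** Cryo-electron microscopy is the alignment problem in which each copy of a three dimensional signal is deformed, rotated, projected, and placed at an unknown position in one large noisy image. We give an algorithm that recovers the distribution of shapes from this image at any noise level $\sigma$, without locating any copy. The shapes may form a continuum with $q$ parameters, and the joint law of shapes and orientations is unknown. In the worst case, accuracy $\varepsilon$ requires $\exp(\varepsilon^{-\Omega(1)})$ copies. We prove that once an arbitrary family of shapes receives a random perturbation of size $\delta$, the number of copies and the running time are polynomial in $\sigma$, $1/\varepsilon$ and $1/\delta$, for each fixed $q$. The main step computes the characteristic function of the clean images from moments of bounded order by a matrix exponential, which avoids the exponential cost of Gaussian deconvolution.

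## 1 Introduction

We study the following alignment problem. A molecule takes a continuum of shapes, given by densities $f_\theta:\mathbb R^3\to\mathbb R$ for $\theta\in\Theta=[-1,1]^q$. A *particle* is a triple $z=(\theta,R,t)$ in $\mathcal Z=\Theta\times SO(3)\times\mathbb R^2$, and its image is the projection
$$I_z(x)=\int_{\mathbb R} f_\theta\big(R^T(x-t,y)\big)\,dy,\qquad x\in\mathbb R^2 .$$
On a square of area $N$ we observe the *micrograph*
$$Y=\sum_i I_{z_i}+\sigma\xi, \tag{1}$$
where $\xi$ is Gaussian white noise and $\sigma\ge1$ is known. The $z_i$ form a Poisson process of intensity $\rho(d\theta,dR)\,dt$, so there are about $N$ particles. The densities, the particles and the probability law $\rho$ are all unknown. The marginal $\mu$ of $\theta$ is arbitrary. We ask only that no orientation be missing:
$$\rho\ \ge\ \Lambda^{-1}\,\mu\otimes\mathrm{Haar}. \tag{2}$$

Fix an integer $r\ge1$ and put
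$$\|f\|_*=\sup_\theta\|f_\theta\|_{C^r}+\sup_{\theta\ne\theta'}\frac{\|f_\theta-f_{\theta'}\|_\infty}{|\theta-\theta'|}.$$
We call $f$ an *ensemble* if $\|f\|_*\le\Lambda$ and each $f_\theta$ is supported in the unit ball, with mass one and centroid zero. An *$\varepsilon$-reconstruction* is a finite list of volumes $\hat f_n$ with probabilities $w_n$ such that, under some coupling of $n\sim w$ and $\theta\sim\mu$,
$$\Pr\Big(\min_{O\in O(3)}\|\hat f_n-f_\theta\circ O\|_\infty>\varepsilon\Big)\le\varepsilon .$$
It thus describes both the shapes and how often they occur. The minimum over $O$ is unavoidable.

Model (1) combines two major difficulties of cryo-electron microscopy (cryo-EM). One is the detection limit: particles of a small molecule cannot be located in the noise [15, 8]. The other is continuous heterogeneity, which is treated in practice by covariance estimation, deformation models and neural networks [19, 16, 28].

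The natural approach is to locate the particles, align them, and average. For large $\sigma$ the first step is already impossible [8]. One could instead estimate the law of the clean images by dividing an empirical characteristic function by that of the noise. This amplifies errors exponentially, and it gives only logarithmic rates, even for laws on manifolds [11, 13]. We show in Section 2 that for worst case molecules no method achieves better than a logarithmic rate.

Bandeira, Charikar, Singer and Zhu [6] met a similar situation for cyclic shifts. They contrasted worst case hardness with the good behavior of typical instances, and asked about sample complexity and about harder groups. Moments have since provided many answers. For a fixed generic signal, the sample complexity under cyclic shifts is $\sigma^6$ [24], and in general it is governed by the first order at which moments identify the orbit [5]. For cryo-EM with located particles, moments go back to Kam [18]. Local identifiability from three moments is proved in [12], and global recovery is addressed in [4].

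Algorithms whose cost is controlled as the resolution grows are scarcer. Moitra and Wein [23] treat random signals under planar rotations, and Liu and Moitra [22] give a quasi-polynomial smoothed analysis over $SO(3)$. Both allow finitely many shapes, and neither has projections or translations. Reconstruction directly from micrographs was proposed in [8]. Sample complexity bounds are known for versions with one signal and no projection [1, 3, 21]. We know of no earlier polynomial guarantee for (1), even when $q=0$.

Our algorithm rests on one observation. Fine detail in a molecule makes different images nearly orthogonal at high frequencies. As a result, polynomials of *bounded* degree in the pixels approximate every Lipschitz function of the hidden variable $z$ (Section 3). The algorithm does not know these polynomials, but their existence lets it close the hierarchy of moment equations and compute the law of the clean images (Section 4). Common lines then assemble the images into volumes (Section 5).

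Several ingredients are borrowed. Smoothed analyses of Gaussian mixtures use tensor powers to separate components [2, 9]. Truncated multiplication operators underlie Gauss quadrature [14]. Our random projection follows Hunt and Kaloshin [17], and the last step is a form of angular reconstitution [26].

**Contributions:** Our main result, Theorem 3.2, gives an $\varepsilon$-reconstruction of any randomly perturbed ensemble from
$$N=\sigma^{O(q+1)}(\varepsilon\delta)^{-C}$$
particles, in polynomial time. One algorithm handles unknown positions, projections, an unknown orientation law, and continuous heterogeneity, with no band limit on the molecule. Theorem 2.1 shows that the perturbation cannot be dropped. The exponents are large and we make no claim that they are optimal.

Throughout, $C$ and $c$ are positive constants depending only on $q,r,\Lambda$ and on the exponent $\alpha$ and bump $\kappa$ fixed in Section 3. Time counts real arithmetic operations, and reading the integral of $Y$ over a pixel costs one operation. We write $s=q+5=\dim\mathcal Z$. The metric on $\mathcal Z$ is the sum of the Euclidean distances in $\theta$, $R$ and $t$.

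## 2 Worst case ensembles

**Theorem 2.1.** *Let $q=0$, let $\rho$ be Haar measure, and let $\Lambda$ be large enough in terms of $r$. For small $\varepsilon$, any method that finds an $\varepsilon$-reconstruction of every ensemble with probability $3/4$ needs $N\ge\exp(c\,\varepsilon^{-1/r})$.*

**Proof.** (outline) Add to a fixed molecule a ripple of azimuthal frequency $M\approx\varepsilon^{-1/r}$. The sign of the ripple is invisible to all moments of order at most $M/3$, and the higher moments carry exponentially little information. This adapts the hard signals of [7]. The full proof is in Appendix A. ∎

## 3 Smoothed ensembles

At high resolution, proteins resemble random collections of atoms. This is the basis of Wilson statistics [25]. Our perturbation is a Gaussian version of that picture, made of small blobs with random amplitudes that move as $\theta$ changes.

**Definition 3.1.** A *motion* is a family of random points $\Phi_\theta(\omega)$, $\theta\in[-2,2]^q$, in the ball of radius $1/2$, defined on a probability space $\Omega$, with the following properties for some $\alpha\in(0,1]$.

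- (M1) The first two derivatives in $\theta$ are bounded by $\Lambda$, and each $\Phi_\theta$ has a density bounded by $\Lambda$.
- (M2) For all $\theta,\theta'$, unit vectors $u,u'$, $y\in\mathbb R$ and $\eta>0$,
$$\Pr_\omega\big(|u\cdot\Phi_\theta-u'\cdot\Phi_{\theta'}-y|\le\eta\big)\le\Lambda\left(\frac{\eta}{|\theta-\theta'|+|u-u'|+|y|}\right)^{\alpha}.$$

Here are two examples, valid for large enough $\Lambda$.

- Take $\omega=(x,V)$ uniform in a small cube of $\mathbb R^3\times\mathbb R^{3\times q}$ and $\Phi_\theta=x+V\theta$. This has $\alpha=1$, and gives a perturbation that can be applied to any ensemble.
- Take $x$ uniform in a small ball and $\Phi_\theta=x+\sum_i\theta_iV_i(x)$. Here the $V_i$ are small polynomial vector fields of degree at most $d$, whose $3q$ components are linearly independent modulo affine functions. This has $\alpha=1/d$. It describes a single random molecule carried along by deformations like those of [16].

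In both cases the expression in (M2) is a polynomial in $\omega$ whose coefficient norm is comparable to the denominator. So (M2) follows from the Remez inequality [10]: a polynomial of degree $d$ with supremum one on a convex body is at most $\eta$ in modulus on at most a $C\eta^{1/d}$ fraction of the body.

Fix a smooth radial bump $\kappa\ge0$, $\kappa\ne0$, supported in the unit ball, and let $\psi=\Delta^r\kappa$. For $K=2,4,8,\dots$ let $W_K$ be independent Gaussian white noises on $\Omega$. Define
$$g=\sum_K g^K,\qquad g^K_\theta(x)=K^{-r-1/8}\,K^{3/2}\int_\Omega\psi\big(K(x-\Phi_\theta(\omega))\big)\,W_K(d\omega). \tag{3}$$
Each $g_\theta$ is supported in the unit ball and has zero mass and zero first moments. Also $\mathbb E\|g\|_*\le C$ (Appendix B), so $\delta g$ is small in the norm that defines ensembles. Put
$$k=4\lceil s/\alpha\rceil .$$

**Theorem 3.2.** *There is a randomized algorithm with the following guarantee. Let $f^0$ be any ensemble, $\Phi$ any motion, and $0<\delta<1/2$. With probability at least $1-\delta$ over $g$, the following holds for $f=f^0+\delta g$, simultaneously for all $\rho$ satisfying (2), all $\sigma\ge1$ and all $0<\varepsilon<1/2$.*

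*From a micrograph of area*
$$N=\sigma^{4k+2}(\varepsilon\delta)^{-C},$$
*the algorithm computes an $\varepsilon$-reconstruction of $f$ with probability at least $1-\varepsilon$, in time $N(\varepsilon\delta)^{-C}$. It is given the constants and $\sigma,\varepsilon,\delta$, but none of $f^0,\Phi,g,\rho$.*

The randomness of $g$ enters only through the next lemma. Let $\ell_{\theta,u}$ be the projection of $f_\theta$ onto the line spanned by a unit vector $u$, that is, its pushforward under $x\mapsto u\cdot x$.

**Lemma 3.3.** *With probability at least $1-\delta$, we have $\|f\|_*\le C$ and the following two properties.*

*(a) Let $K\ge C\delta^{-48}$ be a power of two. Let $v(z)$ list the averages of $I_z$ over the pixels of side $K^{-2r-3}$ in $[-6,6]^2$. Suppose $h:\mathcal Z\to\mathbb C$ is $L$-Lipschitz, $|h|\le2$, and $h=0$ when $|t|_\infty\ge5$. Then there is a polynomial $Q$ of degree at most $k$, with coefficient vector of norm at most $K^C$, such that*
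$$\sup_{z}|Q(v(z))-h(z)|\le C\big(K^{-1/3}+L/K\big).$$

*(b) For all $\theta,\theta'\in\Theta$ and unit vectors $u,u'$,*
$$|\theta-\theta'|+|u-u'|\le C\delta^{-24}\,\|\ell_{\theta,u}-\ell_{\theta',u'}\|_\infty^{1/(2r+4)}.$$

**Proof.** (outline) Use the image of $g^K$ at $z'$ as a matched filter. Its normalized response to $I_z$ is close to a deterministic kernel that peaks at $z=z'$ and has width $1/K$. The $k$th power of this kernel is an approximate identity, so integrating it against $h$ gives (a). Part (b) is a small ball estimate. The full proof is in Appendix B. ∎

From now on we fix an $f$ for which Lemma 3.3 holds. Since $\|f\|_*\le C$, the functions $I_z(x)$ and $\ell_{\theta,u}(y)$ are bounded by $C$ and are $C$-Lipschitz in all their arguments.

## 4 Moment closure

Let $\nu$ be the measure $\rho\otimes dt$ restricted to $|t|_\infty\le7$. It has mass $196$, and it covers every particle that meets $[-6,6]^2$. Its low order moments can be estimated from the micrograph.

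**Lemma 4.1.** *For each $C_1$ there is $C_2$ such that a micrograph of area $N=\sigma^{4k+2}K^{C_2}$ determines all moments $\int v^{\mathbf m}d\nu$, $|\mathbf m|\le 2k+1$, to within $K^{-C_1}$. This holds with probability at least $1-1/K$ and takes time $NK^C$.*

**Proof.** Translates of $[-6,6]^2$ spaced $14$ apart share no particle, so they give at least $cN$ independent samples. Let $x$ be the noiseless vector of pixel averages in one such window. By Campbell's formula [20], the joint cumulant of $x$ with multi-index $\mathbf m\neq0$ equals $\int v^{\mathbf m}d\nu$. These cumulants, and hence the moments of $x$ of any bounded order, are at most $C$.

We observe $x$ plus independent Gaussian noise of standard deviation $\sigma K^{2r+3}$ in each coordinate. The product of Hermite polynomials of degrees $\mathbf m$ for this variance, evaluated at the observation, has conditional mean $x^{\mathbf m}$. Its second moment is at most $\sigma^{2|\mathbf m|}K^C$. Average over the windows, and apply Chebyshev's inequality and a union bound over the $K^C$ multi-indices. Finally, cumulants are fixed polynomials in the moments. ∎

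We want integrals of $e^{i\phi}$, where $\phi$ is a linear function of the image with very large norm. The Taylor series would need moments of very high order. The next lemma uses only low order moments.

Let $m(z)$ be the vector of all monomials of degree at most $k$ in $v(z)$. For a bounded real function $\phi$ on $\mathcal Z$ and $\lambda>0$, put
$$H=\lambda\,\mathrm{Id}+\int mm^Td\nu,\qquad A=H^{-1/2}\Big(\int\phi\,mm^Td\nu\Big)H^{-1/2}.$$

**Lemma 4.2.** *Suppose that for each $\tau\in[0,1]$ there is a complex vector $a_\tau$ with*
$$\|e^{i\tau\phi}-a_\tau\cdot m\|_{L^2(\nu)}+\sqrt\lambda\,|a_\tau|\le\gamma .$$
*Then for every real vector $b$,*
$$\Big|\int (b\cdot m)\,e^{i\phi}d\nu-b^TH^{1/2}e^{iA}H^{-1/2}\!\int m\,d\nu\Big|\le\gamma\,\|\phi\|_\infty\,(b^THb)^{1/2}. \tag{4}$$

**Proof.** Let $Sa=a\cdot m$, viewed as a map into $L^2(\nu)$, so that $H=\lambda+S^*S$. Set $U=SH^{-1/2}$ and $P=UU^*$. Then $\|U\|\le1$, $0\preceq P\preceq\mathrm{Id}$, and $A=U^*\phi U$.

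The operator $(\mathrm{Id}-P)S=\lambda SH^{-1}$ has norm at most $\sqrt\lambda$. The hypothesis therefore gives
$$\|(\mathrm{Id}-P)e^{i\tau\phi}\|_{L^2(\nu)}\le\gamma .$$
The vector $y(\tau)=U^*e^{i\tau\phi}$ satisfies
$$y'=iAy+iU^*\phi\,(\mathrm{Id}-P)e^{i\tau\phi}.$$
Since $A$ is symmetric, $e^{i\tau A}$ is unitary, and Duhamel's formula gives $|y(1)-e^{iA}y(0)|\le\gamma\|\phi\|_\infty$. Now pair with $H^{1/2}b$ and use $H^{1/2}y(\tau)=\int m\,e^{i\tau\phi}d\nu$. ∎

If $\phi$ is linear in $v$, the approximation in (4) involves only moments of order at most $2k+1$. We use it to recover the law of the clean, centered images.

**Theorem 4.3.** *Let $\eta\le c\delta$ be a negative power of two. From a micrograph of area $N=\sigma^{4k+2}\eta^{-C}$ one can compute, in time $N\eta^{-C}$, at most $\eta^{-C}$ piecewise constant images $J_n$ on $[-1,1]^2$ with weights $w_n>0$. With probability at least $1-\eta$, there are nonzero measures $\rho_n$ on $\Theta\times SO(3)$ such that:*

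1. *$\|J_n-I_{\theta,R,0}\|_\infty\le C\eta$ for $\rho_n$-almost every $(\theta,R)$;*
2. *$\|\sum_n\rho_n-\rho\|_{TV}\le C\eta$ and $\sum_n\big|w_n-\|\rho_n\|\big|\le\eta$;*
3. *every set $E$ with $\rho(E)>4\eta^s$ has $\rho_n(E)>0$ for some $n$.*

**Proof.** *Step 1: random coordinates.* Let $p(z)\in\mathbb R^D$, $D=64\eta^{-2}$, list the averages of $I_z$ over the pixels of side $\eta$ in $[-4,4]^2$. Draw a standard Gaussian matrix $\Sigma$ of size $4s\times D$, and set $\varphi(z)=\Sigma p(z)$. We claim that with probability at least $1-\eta/2$ the rows of $\Sigma$ have $\ell_1$ norm at most $D$, and for all particles with $|t|_\infty\le7$,
$$|\varphi(z)-\varphi(z')|_\infty\le2\eta^5\ \Longrightarrow\ |p(z)-p(z')|_\infty\le\eta. \tag{5}$$

The bound on the rows is standard concentration. Given it, take a net of mesh $c\eta^7$, which has at most $C\eta^{-7s}$ points. A violation of (5) yields two net points with $|p-p'|_\infty\ge\eta/2$ and $|\varphi-\varphi'|_\infty\le3\eta^5$. For a fixed pair this has probability at most $(C\eta^4)^{4s}$. The union bound over pairs is $C\eta^{2s}$, which proves the claim.

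*Step 2: a partition of $\nu$.* The tents
$$\chi_n(y)=\prod_i\big(1-|y_i\eta^{-5}-n_i|\big)_+,\qquad n\in\mathbb Z^{4s},$$
sum to one. The range of $\varphi$ lies in $[-CD,CD]^{4s}$, and $n_*\le\eta^{-C}$ tents meet this cube. Put $\nu_n=\chi_n(\varphi)\,\nu$ and $\tau_0=\eta^s/(4n_*)$. We show how to compute $\|\nu_n\|$ and each coordinate of $\int p\,d\nu_n$ to within $\tau_0^2$.

By Fejér's theorem with its Lipschitz rate, each tent is within $c\tau_0^2$ on the cube of a trigonometric polynomial. This polynomial has at most $\eta^{-C}$ terms, coefficients bounded by one, and frequencies $|\beta|\le\eta^{-C}$. So it suffices to compute
$$\int e^{i\beta\cdot\varphi}d\nu\qquad\text{and}\qquad\int p\,e^{i\beta\cdot\varphi}d\nu \tag{6}$$
to within $\eta^{C_3}$, for a constant $C_3$.

Let $K$ be a large power of $1/\eta$, and let $\phi=\beta\cdot\varphi$. Then $\phi$ is linear in $v$ and vanishes for $|t|_\infty\ge5$. Its supremum and Lipschitz constant are at most $\eta^{-C}$, with $C$ independent of $K$. Apply Lemma 3.3(a) to $h=e^{i\tau\phi}-1$, and take $\lambda=K^{-C}$ small enough. This verifies the hypothesis of Lemma 4.2 with $\gamma\le\eta^{-C}K^{-1/3}$.

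The constant $1$ and the coordinates of $p$ have the form $b\cdot m$ with $b^THb\le C$. Hence (4) gives (6) with error $\eta^{-C}K^{-1/3}$. We choose $K=\eta^{-C_4}$ to make this less than $\eta^{C_3}/2$.

We evaluate the formula in (4) with the estimates of Lemma 4.1. Recall that $H\succeq\lambda\,\mathrm{Id}$, and that $\|e^{iA}-e^{iA'}\|\le\|A-A'\|$ for symmetric matrices. So small errors in the moments are amplified by at most $K^C$, and a large enough $C_1$ suffices. All matrices have size at most $K^C$, so the computation takes polynomial time.

Let $w_n$ be the estimate of $\|\nu_n\|$. Discard the indices with $w_n<\tau_0$. Their total mass is at most $2\tau_0n_*\le\eta^s$. For each remaining index, divide the estimate of $\int p\,d\nu_n$ by $w_n$, and view the result as a piecewise constant image $\tilde J_n$. By (5),
$$\|\tilde J_n-I_z\|_{L^\infty([-4,4]^2)}\le C\eta\qquad\text{for $\nu_n$-almost every }z. \tag{7}$$

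*Step 3: complete particles.* Keep $n$ only if $\int_{[-2,2]^2}\tilde J_n\ge1/2$. By (7), the corresponding particles then meet $[-2,2]^2$, so they lie entirely in $[-4,4]^2$. Hence $\hat t_n=\int x\tilde J_n(x)\,dx$ is within $C\eta$ of their position $t$.

Among these indices keep those with $|\hat t_n|_\infty\le1/2$. Let $J_n$ be $\tilde J_n(\cdot+\hat t_n)$ restricted to $[-1,1]^2$, and let $\rho_n$ be the $(\theta,R)$-marginal of $\nu_n$. This gives property 1.

The retained measures live on $|t|_\infty\le1/2+C\eta$. Apart from the mass discarded in Step 2, they exhaust $\nu$ on $|t|_\infty\le1/2-C\eta$. Since $[-1/2,1/2]^2$ has area one, property 2 follows. Property 3 follows by considering $E\times[-1/4,1/4]^2$. ∎

## 5 Common lines

The list $J_n$ does not say which images show the same shape, or from which direction. We recover both from one dimensional projections.

Partition $\Theta$ into cubes of side $\eta$. Call $\theta$ *heavy* if its cube has $\mu$-mass at least $\eta^{q+1}$. The other values of $\theta$ have total mass at most $C\eta$.

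For heavy $\theta$ and any $R$, the product of this cube with the $\eta$-ball around $R$ has $\rho$-mass at least $c\eta^{q+4}>4\eta^s$, by (2). So by Theorem 4.3, some $J_n$ is within $C\eta$ of $I_{\theta,R,0}$.

A *line* is the projection of some $J_n$ onto a direction $e$ from an $\eta$-net of the unit circle. A line $L$ *represents* $(\theta,u)$ if $\|L-\ell_{\theta,u}\|_\infty\le C_0\eta$. For a large enough constant $C_0$, two facts hold.

- (i) The line of $J_n$ in direction $e$ represents $(\theta,R^T(e,0))$, for $\rho_n$-almost every $(\theta,R)$.
- (ii) For heavy $\theta$ and any unit vectors $u,u'$, some $J_n$ has lines representing $(\theta,u)$ and $(\theta,u')$.

For (ii), choose $R$ whose image plane contains $u$ and $u'$.

Two lines *match* if their uniform distance is at most $2C_0\eta$. Given lines $L,L'$, look for an image whose lines in some directions $e,e'$ match $L,L'$ respectively. If there is one, set $\cos(L,L')=e\cdot e'$, using the first one found. Otherwise leave $\cos(L,L')$ undefined. Let
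$$\zeta=C\delta^{-24}(4C_0\eta)^{1/(2r+4)},$$
with $C\ge1$ as in Lemma 3.3(b).

**Lemma 5.1.** *Let $L,L'$ represent $(\theta,u),(\theta',u')$. If $\cos(L,L')$ is defined, then $|\theta-\theta'|\le2\zeta$ and $|\cos(L,L')-u\cdot u'|\le2\zeta$. If $\theta=\theta'$ is heavy, then $\cos(L,L')$ is defined.*

**Proof.** By (i), the two matching lines represent pairs $(\bar\theta,\bar u)$ and $(\bar\theta,\bar u')$ with $\bar u\cdot\bar u'=e\cdot e'$. Then $\|\ell_{\theta,u}-\ell_{\bar\theta,\bar u}\|_\infty\le4C_0\eta$, so Lemma 3.3(b) puts $(\bar\theta,\bar u)$ within $\zeta$ of $(\theta,u)$. Likewise $(\bar\theta,\bar u')$ is within $\zeta$ of $(\theta',u')$. This proves the first claim. The second follows from (ii). ∎

**Proof of Theorem 3.2.** Run Theorem 4.3, with $\eta$ to be chosen below. For each $n$, fix a line $L_1$ of $J_n$ and try all pairs of lines $L_2,L_3$. For each line $L$ whose three cosines are defined, put
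$$\hat u(L)=\big(\cos(L,L_1),\cos(L,L_2),\cos(L,L_3)\big).$$
Accept the pair if both of the following hold:

- the three cosines among $L_1,L_2,L_3$ are defined and are at most $2\zeta$ in modulus;
- every point of a fixed $\zeta$-net of the unit sphere is within $4\zeta$ of some $\hat u(L)$.

Fix a $\rho_n$-typical $(\theta,R)$, so that $L_1$ represents some $(\theta,u_1)$.

*If $\theta$ is heavy, some pair is accepted.* Complete $u_1$ to an orthonormal basis $u_1,u_2,u_3$. By (ii) there are lines $L_2,L_3$ representing $(\theta,u_2),(\theta,u_3)$, and every $(\theta,u)$ is represented by some line. Lemma 5.1 then verifies both conditions.

*Every accepted pair gives an accurate volume.* Let $L_2,L_3$ represent $(\theta_2,u_2),(\theta_3,u_3)$. Lemma 5.1 gives $|u_i\cdot u_j|\le4\zeta$ for $i\neq j$. So some $O\in O(3)$ has rows within $C\zeta$ of $u_1,u_2,u_3$.

Suppose $\hat u(L)$ is defined and $L$ represents $(\theta',u')$. The same lemma gives $|\theta'-\theta|\le2\zeta$ and $|\hat u(L)-Ou'|\le C\zeta$. Therefore we know the projection of $f_\theta\circ O^{-1}$ onto every direction to within $C\zeta$. By the Fourier slice theorem, we know its Fourier transform to within $C\zeta$ at every frequency.

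Invert this transform with a smooth cutoff at frequency $F$, using a Riemann sum of mesh $\zeta$, on voxels of side $1/F$ covering the unit ball. Since $f_\theta$ is Lipschitz, the result $\hat f_n$ satisfies
$$\|\hat f_n-f_\theta\circ O^{-1}\|_\infty\le C/F+C\zeta F^3.$$
Take $F=C/\varepsilon$, and take $\eta$ of order $(c\,\varepsilon^4\delta^{24})^{2r+4}$ so that $\zeta\le c\varepsilon^4$. The error is then at most $\varepsilon$.

Set $\hat f_n=0$ if no pair is accepted, and output the $\hat f_n$ with the weights $w_n$ normalized to sum to one. By Theorem 4.3, the measure $\sum_n\rho_n\otimes\delta_n$ is within $C\eta$ in total variation of a coupling of $\rho$ and $w$. Under this measure, the error exceeds $\varepsilon$ only if $\theta$ is not heavy, which has mass at most $C\eta$. So the output is an $\varepsilon$-reconstruction. There are $\eta^{-C}$ lines, so the search takes time $\eta^{-C}$. ∎

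## 6 Generalizations and Future Work

Sections 4 and 5 use only the conclusions of Lemma 3.3. The algorithm therefore applies to any deterministic ensemble with those properties. For a given $\varepsilon$, only the scales $K\le(\varepsilon\delta)^{-C}$ of (3) are needed. Lemma 4.2 uses nothing about the group or the projection, and may be useful for other latent variable models.

The main weakness of the result is quantitative. The moment order $2k+1$ is far above the orders used in practice, and the algorithm relies on detail at a resolution much finer than $\varepsilon$. We do not know the smallest order that allows polynomial time recovery, or how it must grow with $q$.

Model (1) is also idealized. It omits the contrast transfer function, assumes white noise, and allows particles to overlap. Condition (M2) excludes textures that ride on a motionless rigid domain. Products of local matched filters may be able to handle that case.

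## Appendix A. The worst case lower bound

**Two molecules.** Let $F$ be $\kappa$ times a cubic polynomial. We may prescribe its moments of order at most three freely. Choose mass one, centroid zero, a diagonal second moment matrix with distinct entries, and $\int x_i^3F\ne0$ for $i=1,2,3$.

Let $\varphi$ be the azimuthal angle about the third axis. Let $b\ne0$ be a smooth, axially symmetric bump in the unit ball, supported away from that axis. For an integer $M\ge4$ put
$$f^\beta=F+M^{-r}\,b\cos(M\varphi+\beta).$$
These are ensembles for large $\Lambda$, and they share the moments of $F$ up to order three.

Suppose $\|f^0-f^\pi\circ O\|_\infty\le\eta$. The second moments force $O$ to be within $C\eta$ of a diagonal sign matrix. For small $\eta$, the third moments force all signs to be positive. Since $f^\pi$ is Lipschitz, $\|f^0-f^\pi\|_\infty\le C\eta$. Hence the two orbits are at distance at least $cM^{-r}$. For $M=\lfloor c\varepsilon^{-1/r}\rfloor$, no output is an $\varepsilon$-reconstruction of both.

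**Matching moments.** Restrict all images to the observed square, and let $T_d(\beta)=\iint (I^\beta_{R,t})^{\otimes d}\,dR\,dt$. This tensor is $d$-linear in the molecule, and it does not change when the molecule is rotated by an angle $\tau$ about the third axis.

Expand the rotated molecule in azimuthal frequencies. Those of $F$ are at most $3$ in modulus. So a term of $T_d$ containing $e^{il\beta}$ with $l\ne0$ carries a factor $e^{i(lM+j)\tau}$ with $|j|\le3(d-1)$. If $d\le M/3$, averaging over $\tau$ removes every such term. Thus $T_d(0)=T_d(\pi)$ for $d\le M/3$.

Also, $\|T_d\|_2^2\le NC^d$ for $N\geq 1$, because two images overlap only if their centers are within distance two.

**Total variation.** Let $Y_\tau$ contain particles of type $f^\pi$ at rate $\tau$ and of type $f^0$ at rate $1-\tau$. Only a region of finite intensity affects the square. For a test $\Psi$ with values in $[0,1]$, the differentiation formula for Poisson processes [20, Chapter 19] gives
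$$\frac{d}{d\tau}\mathbb E\,\Psi(Y_\tau)=\iint\mathbb E\big[\Psi(Y_\tau+I^\pi_{R,t})-\Psi(Y_\tau+I^0_{R,t})\big]\,dR\,dt .$$
Put $\mathcal E(I)=\exp\big(\langle\xi,I\rangle/\sigma-\|I\|_2^2/(2\sigma^2)\big)$. By the Cameron–Martin formula, the derivative equals $\mathbb E[\Psi(Y_\tau)S]$, where
$$S=\iint\big(\mathcal E(I^\pi_{R,t})-\mathcal E(I^0_{R,t})\big)\,dR\,dt .$$
Since $\mathbb E\,\mathcal E(I)\mathcal E(I')=e^{\langle I,I'\rangle/\sigma^2}$, for large $M$ we get
$$\mathbb E S^2=\sum_{d\ge1}\frac{\|T_d(\pi)-T_d(0)\|_2^2}{\sigma^{2d}\,d!}\le 4N\sum_{d>M/3}\frac{C^d}{d!}\le Ne^{-2M}.$$
The two micrograph laws are therefore within $\sqrt N e^{-M}$ in total variation. Success with probability $3/4$ on both requires this distance to be at least $1/2$. This proves Theorem 2.1. ∎

## Appendix B. Proof of Lemma 3.3

We use Dudley's inequality, the Hanson–Wright inequality and Gaussian concentration in their standard forms [27].

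**Regularity.** Take the norm $\|g^K\|_*$ over all $\theta\in[-2,2]^q$. By (M1), the $x$-derivatives of $g^K$ of order at most $r$ and its first $\theta$-derivatives have variance at most $CK^{-1/4}$. Their increments have standard deviation at most $K^C$ times the displacement. Dudley's inequality gives
$$\mathbb E\|g^K\|_*\le CK^{-1/8}\sqrt{\log K}.$$
By Markov's inequality, the event
$$\mathcal G=\Big\{\sum_K\|g^K\|_*\le C/\delta\Big\}$$
has probability at least $1-\delta/2$. On $\mathcal G$ we have $\|f\|_*\le C$.

Fix a power of two $K\ge K_0=C\delta^{-48}$. Write $W=W_K$ and $f=f'+\delta g^K$. We condition on $f'$, which is independent of $W$, and assume $\|f'\|_*\le C$, as is the case on $\mathcal G$.

The estimates (10) and (13) below fail within $\mathcal G$ with probability at most $K^C\exp(-cK^{1/24})$. The sum of these probabilities over $K\ge K_0$ is at most $\delta/2$.

**The matched filter.** Let $\psi_2$ be the projection of $\psi$ to the plane. It is nonzero, radial, supported in the unit disc, and orthogonal to polynomials of degree less than $2r$. Put $\psi_{2,K}(x)=K\psi_2(Kx)/\|\psi_2\|_2$. Let $x_z(\omega)\in\mathbb R^2$ be $t$ plus the first two coordinates of $R\Phi_\theta(\omega)$.

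The image of $\delta g^K$ at $z$ is $aG_z$, where
$$a=\delta\|\psi_2\|_2K^{-r-5/8}\ge K^{-r-1},\qquad G_z=A_zW=\int\psi_{2,K}(\cdot-x_z(\omega))\,W(d\omega).$$
The operator $A_z:L^2(\Omega)\to L^2(\mathbb R^2)$ has Hilbert–Schmidt norm one, and its adjoint is $A_z^*u=(\psi_{2,K}*u)(x_z)$. The point $x_z$ has a bounded density and $\|\psi_{2,K}\|_1\le C/K$. Together with the vanishing moments of $\psi_2$, this gives
$$\|A_z\|_{op}\le C/K,\qquad\|A_z^*u\|\le CK^{-1-r}\|u\|_{C^r}. \tag{8}$$

Let $I'_z$ be the image of $f'$. For $z\in\mathcal Z$ and $z'$ with $\theta'\in[-2,2]^q$, define
$$\Gamma(z',z)=\frac{\langle G_{z'},I_z\rangle}{a}=\langle G_{z'},G_z\rangle+\frac{\langle G_{z'},I_z'\rangle}{a}.$$
Its conditional mean is
$$\bar\Gamma(z',z)=\mathbb E_\omega\,\Xi\big(K(x_{z'}-x_z)\big),\qquad\Xi=\frac{\psi_2*\psi_2}{\|\psi_2\|_2^2}.$$
This formula defines $\bar\Gamma$ whenever $\theta,\theta'\in[-2,2]^q$. The function $\Xi$ is smooth, is supported in the disc of radius two, and satisfies $|\Xi|\le\Xi(0)=1$.

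The first two rows of a rotation determine the third. So applying (M2) to one of the two coordinates of $x_{z'}-x_z$ gives
$$|\bar\Gamma(z',z)|\le C\big(1+K\,d(z,z')\big)^{-\alpha}. \tag{9}$$

The term $\langle G_{z'},G_z\rangle$ is a Gaussian quadratic form, and by (8) its operator has Hilbert–Schmidt norm at most $C/K$. The other term of $\Gamma$ is a centered Gaussian with standard deviation at most $CK^{-3/8}/\delta$. Hence for a fixed pair,
$$\Pr\big(|\Gamma-\bar\Gamma|>K^{-1/3}/2\big)\le C\exp(-cK^{1/24}).$$
On $\mathcal G$, both kernels are $K^C$-Lipschitz. A union bound over a net of $K^C$ pairs gives
$$|\Gamma(z',z)-\bar\Gamma(z',z)|\le K^{-1/3}\qquad\text{whenever }|t|_\infty,|t'|_\infty\le7. \tag{10}$$

Now let $|t'|_\infty\le5$, so that $G_{z'}$ is supported in $[-6,6]^2$. Replace $I_z$ in the definition of $\Gamma$ by its pixel averages, and call the result $\tilde\Gamma(z',z)$. This is a linear function of $v(z)$. On $\mathcal G$ we have $\|G_{z'}\|_1/a\le C/a^2\le CK^{2r+2}$, and the pixels have side $K^{-2r-3}$. So $|\tilde\Gamma-\Gamma|\le C/K$.

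**Part (a).** Regard $\mathbb R^q\times SO(3)\times\mathbb R^2$ as a direct product group with Haar measure, and write $|e|$ for the distance from $e$ to the identity. Our choice of $k$ is even and satisfies
$$k-1\ge3s,\qquad\alpha(k-1)>s+1.$$
By (9), for $j\in\{k-1,k\}$ and integration over any bounded region in the domain,
$$\int|\bar\Gamma(ze,z)|^{j}\,de\le CK^{-s},\qquad\int|\bar\Gamma(ze,z)|^{j}\,|e|\,de\le CK^{-s-1}. \tag{11}$$

For $\theta\in[-3/2,3/2]^q$ define
$$S(z)=\int_{|e|\le1/2}\bar\Gamma(ze,z)^k\,de.$$
Since $\bar\Gamma(ze,z)\ge1/2$ for $|e|\le c/K$, we have $S\ge cK^{-s}$.

By (M1), the derivative of $x_{ze}-x_z$ in $z$ is at most $C|e|$. So the derivative of $\bar\Gamma(ze,z)$ in $z$ is at most $CK|e|$, and (11) shows that $S$ is $CK^{-s}$-Lipschitz.

Extend $h$ to $\theta\in[-3/2,3/2]^q$ by nearest point projection onto $\Theta$. Then $h/S$ is bounded by $CK^s$ and is $C(L+1)K^s$-Lipschitz. Define
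$$Q(v(z))=\int\frac{h(z')}{S(z')}\,\tilde\Gamma(z',z)^k\,dz', \tag{12}$$
where the integral is over $\theta'\in[-3/2,3/2]^q$ and $|t'|_\infty\le5$. This is a form of degree $k$ in $v$, with coefficient norm at most $K^C$. For $|t|_\infty>7$ both $Q(v(z))$ and $h(z)$ vanish. For the other $z\in\mathcal Z$, we make three replacements in (12).

1. Replace $\tilde\Gamma$ by $\bar\Gamma$. By (10) and (11), the cost is at most
$$CK^sK^{-1/3}\int\big(|\bar\Gamma|+K^{-1/3}\big)^{k-1}dz'\le CK^{-1/3}.$$
2. Write $z'=ze$ and drop the region $|e|>1/2$. By (9), the cost is at most $CK^{s-\alpha k}\le C/K$.
3. Replace $(h/S)(ze)$ by $(h/S)(z)$. By (11), the cost is at most $C(L+1)/K$.

What remains is exactly $h(z)$. This proves (a).

**Part (b).** Let $\psi_1$ be the projection of $\psi$ to a line, and put $\psi_{1,K}(y)=K^{1/2}\psi_1(Ky)/\|\psi_1\|_2$. The contribution of $\delta g^K$ to $\ell_{\theta,u}$ is $a_1B_{\theta,u}W$, where
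$$a_1=\delta\|\psi_1\|_2K^{-r-9/8},\qquad B_{\theta,u}W=\int\psi_{1,K}(\cdot-u\cdot\Phi_\theta)\,W(d\omega).$$
As before, $\|B_{\theta,u}\|_{HS}=1$ and $\|B_{\theta,u}\|_{op}\le CK^{-1/2}$.

Write $D=|\theta-\theta'|+|u-u'|$, and suppose $D\ge K^{-1/2}/2$. By (M2), the Hilbert–Schmidt inner product of $B_{\theta,u}$ and $B_{\theta',u'}$ is at most $CK^{-\alpha/2}\le1/4$. Consequently
$$X=\|\ell_{\theta,u}-\ell_{\theta',u'}\|_2/a_1$$
satisfies $\mathbb EX^2\ge3/2$, whatever $f'$ is. Moreover $X$ is a $CK^{-1/2}$-Lipschitz function of $W$. Gaussian concentration gives $\Pr(X<1)\le e^{-cK}$.

Take a union bound over a net of mesh $ca_1$. On $\mathcal G$ the projections are $C$-Lipschitz in $(\theta,u)$, and they are supported in $[-1,1]$. We obtain
$$\|\ell_{\theta,u}-\ell_{\theta',u'}\|_\infty\ge a_1/4\ge K^{-r-2}\qquad\text{whenever }D\ge K^{-1/2}. \tag{13}$$

Finally, given any pair with $D>0$, apply (13) with the smallest power of two $K\ge\max(K_0,D^{-2})$. Since $D\le C$, this $K$ is at most $C\delta^{-48}D^{-2}$. Rearranging gives (b). ∎
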